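\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Lk}{\op{Lk}}
\newcommand{\vol}{\op{vol}}
\newcommand{\dist}{\op{dist}}
\newcommand{\cs}{\op{cs}}
\newcommand{\ind}{\op{ind}}
\newcommand{\nul}{\op{null}}

\title{Closed orbits and linking of invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth nowhere vanishing vector field on a rational
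homology $3$-sphere either has a closed orbit, or has an invariant
probability measure whose linking number with every invariant measure
is zero. No contact form or invariant volume is assumed. For these
manifolds the theorem contains the Weinstein conjecture. It also gives
closed orbits for all right-handed vector fields, all geodesible vector
fields, and all smooth nowhere vanishing steady Euler flows. The proof
smooths invariant measures at many scales at once, and compares the
Seiberg--Witten spectral invariants of the resulting closed $2$-forms.
\end{abstract}

\section{Introduction}

The gluing theorem of Hutchings and Taubes \cite{obg} is the foundation
of embedded contact homology. That theory, like its Seiberg--Witten
counterpart, shows that the topology of a $3$-manifold forces every
Reeb vector field on it to have closed orbits \cite{tw}. A general
vector field on $S^3$ need not have any, by Kuperberg's counterexample
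to the Seifert conjecture \cite{kup}. This paper gives a condition for
the existence of closed orbits which applies to arbitrary vector fields
and involves only the linking of their trajectories.

\subsection{Geometric setup}

Let $Y$ be a closed connected oriented $3$-manifold with $H^1(Y;\R)=0$,
and let $X$ be a smooth nowhere vanishing vector field on $Y$. By an
\emph{invariant measure} we mean a finite signed Borel measure
preserved by the flow. Call it \emph{diffuse} if it gives no mass to
any closed orbit.

An invariant measure $\nu$ determines a closed $2$-form $T_\nu$ with
measure coefficients, by
\[
\int_Y\beta\wedge T_\nu=\int_Y\beta(X)\,d\nu,\qquad\beta\in\Omega^1(Y).
\]
Let $\rho_{\nu,\delta}$ be a primitive of the mollification of $T_\nu$
at scale $\delta$. The \emph{linking number} of two diffuse invariant
measures is
\begin{equation}\label{eqn:Lk}
\Lk(\nu,\mu):=\lim_{\delta\to0}\int_Y\rho_{\nu,\delta}\wedge d\rho_{\mu,\delta}.
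\end{equation}
We check in \S\ref{sec:pot} that the limit exists. This symmetric
bilinear form is the asymptotic linking number of Arnold \cite{arnold}
and Ghys \cite{ghys}; see Remark~\ref{rem:ghys}.

\subsection{Statement of the main result}

\begin{theorem}\label{thm:main}
If $X$ has no closed orbit, then there is an invariant probability
measure $\mu$ such that $\Lk(\nu,\mu)=0$ for every invariant measure
$\nu$.
\end{theorem}

Recall that $X$ is \emph{right-handed} if any two invariant probability
measures link positively \cite{ghys}. It is \emph{geodesible} if its
orbits are geodesics of some metric; equivalently, there is a $1$-form
$\lambda$ with $\lambda(X)>0$ and $\iota_Xd\lambda=0$. It is a
\emph{steady Euler flow} if, for some metric, $\op{div}X=0$ and
$\nabla_XX$ is a gradient.

\begin{corollary}\label{cor:main}
$X$ has a closed orbit if it is \emph{(a)} right-handed, \emph{(b)}
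geodesible, or \emph{(c)} a steady Euler flow.
\end{corollary}

Part (a) is immediate. In (b), we have $d\lambda=T_\nu$ for a smooth
signed invariant measure $\nu$, and $\Lk(\nu,\mu)=\int\lambda(X)\,d\mu$
is positive for every invariant probability measure $\mu$. Part (c) is
proved in \S\ref{sec:euler}.

For rational homology spheres, part (b) includes the Weinstein
conjecture, proved by Taubes \cite{tw}, and its extension to stable
Hamiltonian structures by Hutchings--Taubes \cite{shs} and Rechtman
\cite{rechtman}. To our knowledge all three parts were open, even on
$S^3$. The closest earlier results are these. Prasad \cite{prasad}
proved (a) for volume-preserving fields, by showing that they are
reparametrized Reeb fields. Rechtman \cite{rechtman} proved (b) for
fields which are real analytic or volume-preserving. The real analytic
case of (c) is due to Etnyre--Ghrist \cite{eg} and Cieliebak--Volkov
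\cite{cv}, and it is shown in \cite{prt} that smooth steady Euler flows
contain no plugs. Finally, Taubes \cite{tobs} showed that a uniquely
ergodic exact volume-preserving field has zero helicity. On a rational
homology sphere this is a special case of Theorem~\ref{thm:main}.

We do not treat manifolds with $b_1(Y)>0$, where linking is defined
only for null-homologous measures.

\subsection{Guide to the paper}

If the theorem fails, then some signed invariant measure $\nu$ links
positively with every invariant probability measure. A primitive
$\lambda$ of $T_\nu$ can then be chosen with $\lambda(X)>0$. This is
Sullivan's duality \cite{sullivan}, as used by McDuff \cite{mcduff} to
characterize contact type and by Marty \cite{marty} for singular
measures of Anosov flows. The form $\lambda$ is our substitute for a
contact form. It has three defects: $d\lambda$ has no sign, $\lambda$
may be unbounded, and $d\lambda$ vanishes wherever the flow is
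transient.

In \S\ref{sec:pot} we construct such primitives and estimate their
mollifications.

In \S\ref{sec:sw} we address the first defect by defining spectral
invariants for nowhere vanishing closed $2$-forms of nonzero helicity.
The Seiberg--Witten estimates are those of Taubes \cite{tw,tobs}. The
asymptotics are modelled on \cite{cghr,sun}. Orbits of bounded length
are found by differentiating a monotone function, as in Struwe
\cite{struwe}; compare also \cite{fh}. We give the proofs because we
need the invariants to be monotone with no error term.

In \S\ref{sec:ineq} we address the second defect. We approximate $X$ by
divergence-free fields and control their spectral invariants uniformly.
Mollifying at a single scale does not give this control, but a weighted
average over scales does. The outcome is an inequality between linking
numbers on any chain recurrent set without closed orbits.

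In \S\ref{sec:proof} we address the third defect by cutting along tori
transverse to $X$, and deduce Theorem~\ref{thm:main} from this
inequality. Euler flows are treated in \S\ref{sec:euler}.

We fix a Riemannian metric on $Y$ with volume form $\vol$. The letter
$C$ stands for a positive constant that may be increased as needed.

\section{Potentials of invariant measures}\label{sec:pot}

\subsection{Mollification}

Choose a frame of $TY$. For $v\in\R^3$, let $\phi_v$ be the time one
flow of the corresponding vector field. Let $\chi$ be a smooth
probability density supported in the unit ball of $\R^3$ and positive
at $0$. For small $\delta>0$ and a distributional form $A$, set
\[
A_\delta:=\int\phi_{\delta v}^*A\;\chi(v)\,dv.
\]
This form is smooth, and $d(A_\delta)=(dA)_\delta$. Let
$k_\delta(\cdot,y)$ be the density of the random point
$\phi_{\delta v}^{-1}(y)$. Then $0\le k_\delta\le C\delta^{-3}$, the
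kernel vanishes where $\dist(x,y)>C\delta$, and it is at least
$\delta^{-3}/C$ where $\dist(x,y)\le\delta/C$.

For an invariant measure $\nu$, put
\[
f_\delta[\nu](x):=\int k_\delta(x,y)\,d\nu(y),\qquad
P_s[\nu](x):=1+\int\frac{d|\nu|(y)}{(\dist(x,y)+s)^2}.
\]
Since $\phi_{\delta v}$ is within $C\delta$ of the identity in $C^1$,
\begin{equation}\label{eqn:moll}
(T_\nu)_\delta=\iota_Z\vol,\qquad Z=f_\delta[\nu]X+E,\qquad
|E|\le C\delta f_\delta[|\nu|].
\end{equation}

In a flow box, $\nu$ is the product of a transverse measure with $dt$.
An orbit of nonzero mass is closed. So if $\nu$ is diffuse, the
transverse measure has no atoms, and $|\nu|(B(x,s))=o(s)$ uniformly in
$x$. Hence
\begin{equation}\label{eqn:small}
s^2f_s[|\nu|]\to0\quad\text{and}\quad sP_s[\nu]\to0
\qquad\text{uniformly as }s\to0.
\end{equation}

\subsection{Construction of potentials}

\begin{definition}
Let $\nu$ be a diffuse invariant measure supported in a compact
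invariant set $K$. A \emph{potential} for $\nu$ is an $L^1$ one-form
$A$ on $Y$, smooth on $Y\setminus K$, such that:
\begin{itemize}
\item $dA-T_\nu$ is smooth and vanishes near $K$;
\item $A(X)$ agrees almost everywhere with a continuous function, also
written $A(X)$;
\item $|A|\le CP_0[\nu]$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:pot}
There is a potential $A_\nu$ for $\nu$ with $dA_\nu=T_\nu$ on all of $Y$.
\end{lemma}

\begin{proof}
Cover $Y$ by finitely many flow boxes $U_i$, each relatively compact in
a larger one. The larger box has an oriented transverse coordinate
$z_i\in{\mathbb C}$ and a transverse measure $m_i$. On $U_i$ define
\[
b_i:=\frac1{2\pi}\int d\arg(z_i-w)\,dm_i(w).
\]
Then $db_i=T_\nu$ and $b_i(X)=0$. Also
$|b_i|\le C\int|z_i-w|^{-1}d|m_i|(w)\le CP_0[\nu]$.

Near a point of $U_i\cap U_j$ we have $z_j=\psi(z_i)$, where $\psi$ is
an orientation-preserving diffeomorphism on a small disc which takes
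$m_i$ to $m_j$. Up to a smooth closed form, $b_j-b_i$ is the
differential of
\[
\frac1{2\pi}\int\arg\frac{\psi(z_i)-\psi(w)}{z_i-w}\,dm_i(w),
\]
the integral being over this disc. The integrand has a branch which is
bounded and continuous off the diagonal. Since $m_i$ has no atoms, the
integral is continuous.

The Green's operator gives a primitive $A^0$ of $T_\nu$ which is smooth
off $K$. Write $A^0-b_i=du_i$ on $U_i$. By the above, $u_i-u_j$ is
continuous. Choose a partition of unity $\chi_j$ subordinate to the
cover, and set $A_\nu:=A^0-d(\sum_j\chi_ju_j)$. On $U_i$,
\[
A_\nu=\sum_j\chi_jb_j+\sum_j(u_i-u_j)\,d\chi_j,
\]
which has the required properties.
\end{proof}

For any potential $A$ we have $|A_\delta|\le CP_\delta[\nu]$. Moreover
$A_\delta(X)$ differs from the mollification of $A(X)$ by at most
$C\delta P_\delta[\nu]$. Thus
\begin{equation}\label{eqn:conv}
A_\delta(X)\to A(X)\quad\text{uniformly as }\delta\to0.
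\end{equation}
By \eqref{eqn:moll}--\eqref{eqn:conv}, the limit \eqref{eqn:Lk} exists,
and
\begin{equation}\label{eqn:Lk2}
\Lk(\nu,\mu)=\int A_\nu(X)\,d\mu.
\end{equation}
In particular it is weak-$*$ continuous in $\mu$ for fixed $\nu$.

\begin{remark}\label{rem:ghys}
For ergodic $\nu$ and $\mu$, the integral in \eqref{eqn:Lk} is the mean
asymptotic linking number of two typical orbits, each displaced by a
random $\phi_{\delta v}$. The displacement affects only pairs of unit
time segments which come within $C\delta$ of each other. Such a pair
has bounded mutual winding before the displacement, because $X$ is
Lipschitz. It has bounded mean winding afterwards, because $\delta$
divided by the transverse distance has bounded mean. For diffuse
measures the frequency of these pairs tends to zero with $\delta$. So
$\Lk$ is the usual asymptotic linking number.
\end{remark}

We will also use the following standard fact.

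\begin{lemma}\label{lem:gauge}
Let $a$ be a continuous function on $Y$ with positive integral against
every invariant probability measure on a compact invariant set $K$.
Then $a+Xg>0$ on $K$ for some smooth function $g$.
\end{lemma}

\begin{proof}
After decreasing $a$ slightly we may assume that it is smooth. Its
average along the flow over time $[0,t]$ is positive on $K$ for large
$t$, and has the form $a+Xg$.
\end{proof}

\subsection{Averaging over scales}

For small $\eta$ and $0<\epsilon\le\eta^2$, define
\[
S_{\epsilon,\eta}A:=\frac1{2\sqrt\eta}\int_\epsilon^\eta A_\delta\,\delta^{-1/2}d\delta.
\]
The total weight is $1-\sqrt{\epsilon/\eta}$. Fix a diffuse invariant
measure $\m\ge0$. Write $P_s=P_s[\m]$ and $f_\delta=f_\delta[\m]$, and
set
\[
f_{\epsilon,\eta}:=\frac1{2\sqrt\eta}\int_\epsilon^\eta f_\delta\,\delta^{-1/2}d\delta,
\qquad
n_{\epsilon,\eta}:=\frac1{2\sqrt\eta}\int_\ep\,f_\delta\,\delta^{1/2}d\delta,
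\]
both integrals being over $[\epsilon,\eta]$. By \eqref{eqn:moll},
$f_{\epsilon,\eta}$ is the density of $S_{\epsilon,\eta}T_\m$, and
$n_{\epsilon,\eta}$ bounds its failure to be tangent to $X$. The next
lemma says that this failure is negligible even when tested against a
potential at the finest scale $\epsilon$.

\begin{lemma}\label{lem:scales}
We have $P_\epsilon\le C(P_\eta+\eta f_{\epsilon,\eta})$ and
$P_\epsilon n_{\epsilon,\eta}\le o(1)f_{\epsilon,\eta}$ as $\eta\to0$,
uniformly on $Y$ and in $\epsilon\le\eta^2$.
\end{lemma}

\begin{proof}
Put $I_p:=\int_\epsilon^\eta f_\delta\delta^p\,d\delta$. The lower
bound on $k_\delta$ gives
\[
(\dist(x,y)+\epsilon)^{-2}\le C(\dist(x,y)+\eta)^{-2}
+C\int_\epsilon^\eta k_\delta(x,y)\,d\delta.
\]
So $P_\epsilon\le C(P_\eta+I_0)$. The first assertion follows since
$I_0\le\sqrt\eta\,I_{-1/2}$.

Let $q:=\sup_{\delta\le\eta}\sup_Y\delta^2f_\delta$. Splitting the
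integrals at any $s>0$ gives
\[
I_0\le s^{1/2}I_{-1/2}+qs^{-1},\qquad I_{1/2}\le sI_{-1/2}+2qs^{-1/2}.
\]
Taking $s=(q/I_{-1/2})^{2/3}$ when $I_{-1/2}>0$, we get
$I_0I_{1/2}\le6qI_{-1/2}$. Also $I_{1/2}\le\eta I_{-1/2}$. Therefore
$P_\epsilon I_{1/2}\le C(\eta P_\eta+q)I_{-1/2}$, and we conclude by
\eqref{eqn:small}.
\end{proof}

\section{Spectral invariants of closed $2$-forms}\label{sec:sw}

\subsection{Statement of the result}

A \emph{Hamiltonian structure} on $Y$ is a smooth nowhere vanishing
closed $2$-form $\omega=d\rho=\iota_Z\vol$. An \emph{orbit set} of
$\omega$ is a finite, possibly empty, sum of closed orbits of $Z$ with
positive integer coefficients. Define
\[
H(\omega):=\int_Y\rho\wedge d\rho,\qquad
h(\omega):=\op{sign}(H(\omega))\sqrt{|H(\omega)|}.
\]
A \emph{positive path} is a smooth path of $1$-forms $\rho_e$, over a
compact interval, with $\dot\rho_e\wedge d\rho_e>0$. The helicity $H$
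increases along such a path.

\begin{proposition}\label{prop:spec}
For each large even integer $j$ and each Hamiltonian structure $\omega$
with $H(\omega)\ne0$, there are numbers
$c_j^-(\omega)\le c_j^+(\omega)$ in $[-\infty,\infty]$ with the
following properties.
\begin{itemize}
\item[(a)] $\lim_{j\to\infty}c_j^\pm(\omega)/\sqrt j=h(\omega)$.
\item[(b)] Both $c_j^-$ and $c_j^+$ are nondecreasing along any
positive path $\rho_e$ on which $H\ne0$.
\item[(c)] If they are finite on such a path, then there is a
nondecreasing function $c(e)\in[c_j^-(d\rho_e),c_j^+(d\rho_e)]$ such
that, for almost every $e$, the form $d\rho_e$ has an orbit set
$\alpha$ with
\[
\int_\alpha\rho_e=c(e),\qquad\int_\alpha\dot\rho_e\le c'(e).
\]
\end{itemize}
\end{proposition}

The rest of this section is devoted to the proof.

\subsection{The equations}

Fix a spin structure. Write Clifford multiplication by a real $1$-form
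$b$ as $i\sigma(b)$, where $\sigma$ takes an oriented orthonormal
coframe to the Pauli matrices. A real $1$-form $a$ defines a connection
$\nabla_a=\nabla-ia$ with Dirac operator $D_a=D_0+\sigma(a)$, and
\begin{equation}\label{eqn:weitz}
D_a^2=\nabla_a^*\nabla_a+\tfrac14\op{scal}-\sigma(*da).
\end{equation}
Define the $1$-form $\tau(\psi)$ by
$\langle\tau(\psi),b\rangle=\langle\sigma(b)\psi,\psi\rangle$. Then
$\sigma(\tau(\psi))\psi=|\psi|^2\psi$. Put $\cs(a):=\int a\wedge da$.
For a $1$-form $\zeta$, let
\[
\mc L_\zeta(a,\Psi):=-\tfrac12\cs(a)-\tfrac12\int\langle D_a\Psi,\Psi\rangle
+\int\zeta\wedge da.
\]
This is the Chern--Simons--Dirac functional of $-Y$ with an exact
perturbation. If $\zeta=r\rho$ and $\Psi=\sqrt{2r}\psi$, then its
critical points are the solutions of
\begin{equation}\label{eqn:sw}
da=r(\omega-{*\tau(\psi)}),\qquad D_a\psi=0.
\end{equation}
For a solution, set $u:=|\omega|-|\psi|^2$ and $M:=1+r\int|u|$.

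\begin{lemma}\label{lem:est}
Let $\omega$ range over a compact family of Hamiltonian structures, and
let $r\ge1$. Every solution of \eqref{eqn:sw} satisfies:
\begin{itemize}
\item[(a)] $ru\ge-C$, \ $\|\nabla_a\psi\|_2^2\le CM$, \ and \
$\big\|da-ru\,\omega/|\omega|\big\|_2\le C\sqrt M$;
\item[(b)] $\int\lambda\wedge da\ge M/C-C$, uniformly over any compact
family of pairs $(\lambda,\omega)$ with $\lambda\wedge\omega>0$;
\item[(c)] $|da|\le Cr$ and $|\nabla da|\le Cr^{3/2}$;
\item[(d)] $|\cs(a)|\le Cr^{2/3}M^{4/3}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\beta$ be the component of $\psi$ in the negative eigenspace of
$\sigma(*\omega)$. By \eqref{eqn:weitz},
\begin{equation}\label{eqn:second}
\nabla_a^*\nabla_a\psi+2r|\omega|\beta=(ru-\tfrac14\op{scal})\psi.
\end{equation}
Take the pointwise inner product with $\psi$. At a negative minimum of
$u$ we have $d^*d|\psi|^2\ge-C$ and $|\psi|^2\ge1/C$, so $ru\ge-C$. In
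particular $\psi$ is bounded. Integrating gives the bound on
$\nabla_a\psi$.

Projecting \eqref{eqn:second} to the negative eigenspace gives
\[
\big|\nabla_a^*\nabla_a\beta+r(|\omega|+|\psi|^2)\beta\big|\le C(|\nabla_a\psi|+1).
\]
Pairing with $\beta$ and integrating, we obtain
$r\|\beta\|_2\le C\sqrt M$. Since
$*\tau(\psi)=|\psi|^2\omega/|\omega|+O(|\beta|)$, this proves (a).
Part (b) follows from (a).

The first bound in (c) is clear. After rescaling a ball of radius
$r^{-1/2}$ to unit size, the spinor and the curvature are bounded.
Elliptic regularity then gives $|\nabla_a\psi|\le C\sqrt r$, and hence
the second bound.

For (d), take $d^*a=0$. Then
\begin{equation}\label{eqn:green}
|a(x)|\le C\int\dist(x,y)^{-2}|da(y)|\,dy.
\end{equation}
By (a), $\|da\|_1\le CM$. Splitting the integral at distance
$(M/r)^{1/3}$ gives $|a|\le Cr^{2/3}M^{1/3}$, and (d) follows.
\end{proof}

\subsection{Limits of solutions with bounded $M$}

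Let $\omega=d\rho$ be a Hamiltonian structure. Locally choose a spinor
$\psi_0$ with $\tau(\psi_0)=*\omega$. The map
$b\mapsto\sigma(b)\psi_0$ is an isomorphism onto the real orthogonal
complement of $i\psi_0$. The function
$\op{Re}\langle D_0\psi_0,i\psi_0\rangle$ is a multiple of
$d^*\tau(\psi_0)$, which is zero. So there is a unique real $1$-form
$b$ with $D_b\psi_0=0$.

Changing the phase of $\psi_0$ changes $b$ by a closed form. Thus
$\varpi:=db$ is globally defined. Set
$\Theta(\omega):=\int\rho\wedge\varpi$.

\begin{lemma}\label{lem:theta}
Along a smooth path of Hamiltonian structures,
$\dot\Theta=\int\dot\rho\wedge\varpi$.
\end{lemma}

\begin{proof}
Transport the local spinors along the path so that
$\op{Im}\langle\dot\psi_0,\psi_0\rangle=0$. Their transition functions
are then constant along the path. So $\psi_0$ is a section of a fixed
twisted spinor bundle, and $\dot b$ is a global $1$-form. Take the
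$L^2$ inner product of $\sigma(\dot b)\psi_0+D_b\dot\psi_0=0$ with
$\psi_0$. This gives $0=\int\dot b\wedge\omega=\int\rho\wedge\dot\varpi$.
\end{proof}

\begin{lemma}\label{lem:limit}
Fix $\omega$, and let $(a_n,\psi_n)$ solve \eqref{eqn:sw} with
$r_n\to\infty$ and $M$ bounded. Then a subsequence of $da_n$ converges,
as measures, to $\varpi+2\pi\alpha$ for some orbit set $\alpha$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:est}(a), a subsequence converges to a closed form $T$
with measure coefficients. Its singular part with respect to $\vol$ is
$\omega$ times a nonnegative measure.

Take $d^*a_n=0$. By \eqref{eqn:green}, $a_n$ is bounded in $L^{5/4}$.
So $\psi_n$ is bounded in $W^{1,5/4}\cap L^\infty$. Pass to a
subsequence with weak limits $a$ and $\psi$, such that $\psi_n\to\psi$
almost everywhere. Then $da=T$, $D_a\psi=0$, and $\tau(\psi)=*\omega$.

Locally $\psi=g\psi_0$, where $g$ is a circle-valued $W^{1,5/4}$
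function. The Dirac equation forces $a=b-ig^{-1}dg$. Thus
$T-\varpi=d(-ig^{-1}dg)$. Now if $g$ is a circle-valued $W^{1,1}$
function and $d(-ig^{-1}dg)$ is a measure, then this measure is $2\pi$
times an integer multiplicity rectifiable $1$-current \cite{js,abo}. So
$T=\varpi+2\pi\alpha$ for such a current $\alpha$, and $2\pi\alpha$ is
the singular part of $T$.

The current $\alpha$ is closed and positively tangent to $Z$. So in a
flow box it is given by a transverse measure. Rectifiability makes this
measure atomic, with integer weights. Since $\alpha$ has finite mass,
it is a finite sum of closed orbits.
\end{proof}

\subsection{Min-max values}

We use the monopole Floer homology $\check{HM}_*(-Y)$ of \cite{km},
with $\Z/2$ coefficients, in the spin$^c$ structure fixed above. It is
defined after adding an arbitrarily small generic tame perturbation to
$\mc L_\zeta$, and it is independent of the perturbation.

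For a critical point $x$, let $\nul(x)$ be the dimension of the kernel
of the gauge-fixed Hessian. Let $\ind(x)$ be its relative number of
negative eigenvalues, defined by spectral flow. Grade the complex so
that an irreducible generator has degree $\ind(x)$. The generators
lying over a reducible critical point $x$ then have degree at least
$\ind(x)-1$.

Since $b_1(Y)=0$, we can normalize $\ind$ so that, for all large even
$j$, the map $\overline{HM}_j\to\check{HM}_j$ is an isomorphism between
copies of $\Z/2$ \cite[\S\S22, 35]{km}. Fix such a $j$. A
\emph{carrier} of a real number $m$ is a critical point $x$ of
$\mc L_\zeta$ such that
\[
\mc L_\zeta(x)=m,\qquad\ind(x)\le j+1,
\]
and such that $\ind(x)+\nul(x)\ge j$ if $x$ is irreducible. For $\zeta$
in a compact family, the critical points form a compact set modulo
gauge, and a limit of carriers is a carrier.

\begin{lemma}\label{lem:minmax}
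There is a function $m_j(\zeta)$, depending only on $d\zeta$, such that:
\begin{itemize}
\item[(a)] $m_j$ is locally Lipschitz, and
$m_j(\zeta)\le\frac12\int\zeta\wedge d\zeta$.
\item[(b)] $m_j(\zeta)$ has a carrier.
\item[(c)] For a smooth path $\zeta_s$ and almost every $s$, the
derivative of $m_j(\zeta_s)$ lies between the minimum and the maximum
of $\int\dot\zeta_s\wedge da$ over the carriers of $m_j(\zeta_s)$.
\end{itemize}
\end{lemma}

\begin{proof}
For a perturbed functional, take the least $m$ such that the nonzero
class in degree $j$ is represented by generators with critical value at
most $m$.

To compare two such values, use the continuation map given by the
gradient flow of a functional $\mc L_s$ which interpolates between the
two for $s\in[0,1]$. By \eqref{eqn:weitz},
\[
\|\op{grad}\mc L_{\zeta=0}\|_2^2=\|da\|_2^2+\|\nabla_a\Psi\|_2^2
+\tfrac14\int(|\Psi|^4+\op{scal}|\Psi|^2).
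\]
The perturbations have gradient of norm at most $C(1+\|\Psi\|_2)$, so
$\|da\|_2\le C(1+\|\op{grad}\mc L_s\|_2)$. Let $\Delta$ be the $L^2$
distance between the two forms $\zeta$, plus the suprema of the two
small perturbations. If $\Delta$ is small, then along a trajectory
$x(s)$ the functional increases by at most
\[
-\int_\R\|\dot x\|_2^2+C\Delta\int_0^1(1+\|\dot x\|_2)
\le-\tfrac12\int_\R\|\dot x\|_2^2+C\Delta.
\]
This is the energy bound needed to define the continuation isomorphism.
It also shows that the two min-max values differ by at most $C\Delta$.

Letting the perturbation tend to zero therefore defines a locally
Lipschitz function $m_j$. A limit of generators realizing the min-max
is a carrier. The chain map inducing $\overline{HM}\to\check{HM}$ does
not increase the functional, and the reducible critical value is
$\frac12\int\zeta\wedge d\zeta$. This proves (a) and (b).

For (c), recall that exact perturbations suffice to make the
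irreducible critical points nondegenerate, as in \cite[\S3]{tw}. By the
Sard--Smale theorem we may add a fixed small $1$-form to $\zeta_s$ so
that this nondegeneracy holds for almost every $s$. The nondegenerate
irreducible critical points, together with the reducible one, lie on
countably many smooth branches. Along a branch the critical value has
derivative $\int\dot\zeta_s\wedge da$. Two Lipschitz functions have the
same derivative almost everywhere on the set where they agree. This
proves (c) for the modified path.

Now integrate these inequalities over any interval, and let the added
form tend to zero. Fatou's lemma and the compactness of the set of
carriers give the integrated inequalities for the original path. These
imply (c).
\end{proof}

\begin{lemma}\label{lem:index}
In the setting of Lemma~\ref{lem:est},
\[
\big|4\pi^2\ind(x)-\cs(a)\big|+\nul(x)\le Cr^{31/16}.
\]
\end{lemma}

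\begin{proof}
We use Taubes's spectral flow estimate \cite[Prop.~5.5]{tw},
\cite{tsf}. In our notation it says that if $a$ satisfies
Lemma~\ref{lem:est}(c), then the complex spectral flow from $D_0$ to
$D_a$ is $\cs(a)/8\pi^2+O(r^{31/16})$.

The gauge-fixed Hessian differs, by a zeroth order term of norm at most
$C\sqrt r$, from the direct sum of $-D_a$ and a fixed elliptic
operator. By \eqref{eqn:weitz} and Kato's inequality,
$\op{Tr}e^{-D_a^2/r}\le Cr^{3/2}$. So this direct sum has $O(r^{3/2})$
eigenvalues of size $O(\sqrt r)$. This number bounds both $\nul(x)$ and
the remaining spectral flow.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:spec}}

Reversing the orientation of $Y$ changes the sign of $H$, and reverses
both orbits and positive paths. So it suffices to treat $H>0$, and then
to set $c_j^\pm(Y,\omega):=-c_j^\mp(-Y,\omega)$ when $H<0$. For $H>0$,
let $v(r,\omega):=m_j(r\rho)/r$ and define
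\[
2\pi c_j^+(\omega):=\limsup_{r\to\infty}v(r,\omega)-\Theta(\omega),\qquad
2\pi c_j^-(\omega):=\liminf_{r\to\infty}v(r,\omega)-\Theta(\omega).
\]

\emph{Step 1.} We prove (b). Write $\omega_e=d\rho_e$. Let $g_r(e)$ be
the minimum of $\int\dot\rho_e\wedge(da-\varpi_e)$ over the carriers of
$m_j(r\rho_e)$. By Lemmas~\ref{lem:theta} and~\ref{lem:minmax},
\begin{equation}\label{eqn:fatou}
\Big[v(r,\omega_e)-\Theta(\omega_e)\Big]_{e_1}^{e_2}\ge\int_{e_1}^{e_2}g_r(e)\,de.
\end{equation}
By Lemma~\ref{lem:est}(b), we have $g_r\ge-C$, and an upper bound on
$g_r(e)$ bounds $M$ for the minimizing carrier. So
Lemma~\ref{lem:limit} gives $\liminf_{r\to\infty}g_r(e)\ge0$. Now (b)
follows from Fatou's lemma.

\medskip
\emph{Step 2.} We prove (c). By \eqref{eqn:fatou} and Helly's selection
theorem, there is a sequence $r_n\to\infty$ along which $v-\Theta$
converges pointwise, say to $2\pi c(e)$. By Fatou's lemma again, $c$ is
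nondecreasing and $\liminf_ng_{r_n}(e)\le2\pi c'(e)<\infty$ almost
everywhere.

At such an $e$, apply Lemma~\ref{lem:limit} to carriers realizing this
lower limit. We obtain an orbit set $\alpha$ with
$\int_\alpha\dot\rho_e\le c'(e)$. At a carrier,
$v=-\cs(a)/2r+\int\rho_e\wedge da$. The first term tends to zero by
Lemma~\ref{lem:est}(d). Hence $\int_\alpha\rho_e=c(e)$.

\medskip
\emph{Step 3.} We prove (a). Let $R:=2\pi\sqrt j$, $H:=H(\omega)$, and
$\lambda:=*\omega$. We work in the family $\omega+e\,d\lambda$ with
$|e|$ small. The constants below do not depend on $j$.

We have $\min(r^{31/16},r^{2/3}M^{4/3})\le r^{63/64}M$. So
Lemmas~\ref{lem:est}(d) and~\ref{lem:index} show that an irreducible
carrier satisfies
\begin{equation}\label{eqn:cs}
|\cs(a)-R^2|\le C\min(r^{31/16},R^2)+Cr^{63/64}M,
\end{equation}
where the last term can be omitted for $r\le R$. A reducible carrier
satisfies the same upper bound on $\cs(a)-R^2$.

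Given a large $r_\infty$, consider for $1\le r\le r_\infty$ the paths
\[
e_\pm(r):=\pm\Lambda\big(\max(r,R)^{-1/64}-r_\infty^{-1/64}\big),\qquad
v_\pm(r):=v(r,\omega+e_\pm(r)d\lambda).
\]
Here $\Lambda$ is a constant to be chosen, and $j$ is large with
respect to $\Lambda$. The helicity along these paths lies between
$H_\pm:=H\pm CR^{-1/64}$. By Lemma~\ref{lem:minmax}(c), the derivative
$v_\pm'(r)$ lies almost everywhere between the extreme values of
\[
\frac{\cs(a)}{2r^2}+e_\pm'(r)\int\lambda\wedge da
\]
over the carriers. By Lemma~\ref{lem:est}(b), we can choose $\Lambda$
so that the second term absorbs the contribution of the last term in
\eqref{eqn:cs}. At a reducible carrier, $\cs(a)\ge H_-r^2$ and
$\int\lambda\wedge da>0$. Therefore
\[
v_-'\ge\tfrac12\min(H_-,R^2/r^2)-CE(r),\qquad
v_+'\le\tfrac12R^2/r^2+CE(r),
\]
where $E(r):=r^{-2}\min(r^{31/16},R^2)+r^{-65/64}$. Note that
$\int_1^\infty E=O(R^{30/31})$.

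We have $v_-(1)\ge-C$, by compactness of the set of critical points. At
$r_1:=R/\sqrt H$, Lemma~\ref{lem:minmax}(a) gives
$v_+(r_1)\le r_1H_+/2$. Integrate the first inequality from $1$ and the
second from $r_1$. Since $v_\pm(r_\infty)=v(r_\infty,\omega)$, both the
upper and the lower limit of $v(r,\omega)$ equal $R\sqrt H+o(R)$. This
proves (a). \qed

\section{The linking inequality}\label{sec:ineq}

\subsection{Statement of the inequality}

Let $K\subset Y$ be a nonempty compact connected invariant set. Assume
that the flow on $K$ is chain recurrent and has no closed orbit. Write
$d_K:=\dist(\cdot,K)$.

Let $\m\ge0$ and $\nu$ be invariant measures supported in $K$, with
$|\nu|\le C\m$. Let $e_*$ be a nonzero real number. Let $\lambda$ be a
potential for $\nu$, and let $\xi$ be a potential for $\m-e_*\nu$.

\begin{proposition}\label{prop:ineq}
Suppose that:
\begin{itemize}
\item[(i)] $\lambda(X)>0$ on $K$.
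\item[(ii)] $\xi$ is exact on $Y\setminus K$.
\item[(iii)] On $Y\setminus K$ we have $e_*d\lambda=\iota_W\vol$, with
$|W|\le C\lambda(W)$.
\item[(iv)] Every point of $Y\setminus K$ lies on piecewise smooth
paths in $Y\setminus K$ along which $\lambda$ is positive, with both
endpoints arbitrarily close to $K$.
\end{itemize}
Then $e_*^{-1}\int\xi(X)\,d\m\le0$.
\end{proposition}

When $K=Y$, conditions (ii)--(iv) are vacuous. Below, $P_s$,
$f_{\epsilon,\eta}$, and $n_{\epsilon,\eta}$ are those of $\m$. Since
$\m$ is supported in $K$,
\begin{equation}\label{eqn:PK}
P_s(x)\le CP_{d_K(x)+s}(x).
\end{equation}
In particular $d_K|\lambda|\to0$ as $d_K\to0$, by \eqref{eqn:small}.

\subsection{A background vector field}

The mollifications of $T_\m$ may vanish on open sets. To obtain
Hamiltonian structures, we add a very small multiple of the following
field.

\begin{lemma}\label{lem:back}
There exist $s_0,C>0$ such that for every $\eta\in(0,s_0)$ there is a
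smooth nowhere vanishing divergence-free field $G_\eta$ with these
properties:
\begin{itemize}
\item Where $d_K\le2s_0$, we have $G_\eta=gX+E$ with $g>0$ and
$|E|\le C(d_K+\eta)g$.
\item Where $d_K\ge\eta$, we have $|G_\eta|\le C\lambda(G_\eta)$.
\end{itemize}
\end{lemma}

\begin{proof}
There is a constant $C_0\ge2$ such that, for small $s$, every point
with $d_K\le2s$ lies on a closed piecewise smooth path $\gamma$ with
$d_K(\gamma)\le C_0s$ and $|\gamma'-X|\le C_0s$. To see this, take an
$s$-chain in $K$ from a nearest point of $K$ to itself. Then spread
each jump, including those from and to the given point, over a unit of
time.

Mollify finitely many such loops at a very small scale and add them.
This gives a divergence-free field $G^s=g^sX+E^s$ supported in
$\{d_K\le2C_0s\}$, with $|E^s|\le2C_0sg^s$, and with $g^s>0$ on
$\{d_K\le2s\}$.

By (i) and \eqref{eqn:PK}, we can choose $s_0$ so small that
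$\lambda(v)\ge1/C$ whenever $0<d_K\le2C_0s_0$ and $|v-X|\le6C_0d_K$.

The set $\{d_K<s_0\}$ is connected. So by (iv), every point with
$d_K\ge2s_0$ lies on a loop along which $\lambda$ is positive wherever
$d_K\ge s_0$. Mollifying finitely many of these loops gives a
divergence-free field $G^\infty$ with $\lambda(G^\infty)>0$ on
$\{d_K\ge2s_0\}$.

Let $s_k:=2^{-k}s_0$, and stop at the first $k$ with $s_k\le\eta$.
Starting from $G^\infty$, add successively the fields $w_kG^{s_k}$.
Choose $w_k$ so large that, on $\{d_K\le2s_k\}$, the sum of the
previous fields has norm at most $s_kw_kg^{s_k}$. Let $G_\eta$ be the
result.

Given a point with $d_K\le2s_0$, let $k$ be the last index for which
$d_K\le2s_k$. At this point $G_\eta=gX+E$, where
$g=\sum_{l\ge k}w_lg^{s_l}$ and
\[
|E|\le(2C_0+1)s_kg\le3C_0(d_K+\eta)g.
\]
This proves the first assertion, and the second one where
$d_K\le2s_0$. Where $d_K\ge2s_0$, the second assertion holds for each
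summand separately.
\end{proof}

Rescale $G_\eta$ so that $|G_\eta|\le\eta$, and so that
$\iota_{G_\eta}\vol$ has a primitive $\varsigma_\eta$ with
$|\varsigma_\eta|\le\eta$.

\subsection{Comparing different scales}

Let $I$ be a compact interval about $e_*$ which does not contain $0$,
and on which $\m/2\le\m+(e-e_*)\nu\le2\m$. For $e\in I$, define
\[
\rho_{\epsilon,\eta}(e):=S_{\epsilon,\eta}(\xi+e\lambda)+\varsigma_\eta,
\qquad d\rho_{\epsilon,\eta}(e)=:\iota_{Z_{\epsilon,\eta}(e)}\vol.
\]

\begin{lemma}\label{lem:control}
There are a constant $C$ and a function $\kappa(\eta)$ tending to zero
with $\eta$, such that the following holds. Let $\eta$ be small,
$\eta'\le\eta$, $\epsilon\le\eta'^2$, and $e\in I$. Then
$Z=Z_{\epsilon,\eta'}(e)$ vanishes nowhere, and for all
$\delta,\delta'\in[\epsilon,\eta]$ and $A\in\{\lambda,\xi\}$,
\begin{equation}\label{eqn:control}
|Z|+|A_\delta(Z)|\le C\lambda_{\delta'}(Z),\qquad
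|A_\delta(Z)-A_{\delta'}(Z)|\le\kappa(\eta)\lambda_\epsilon(Z).
\end{equation}
\end{lemma}

\begin{proof}
On a fixed neighborhood of $K$, equation \eqref{eqn:moll} and
Lemma~\ref{lem:back} give $Z=fX+E$, where
\begin{equation}\label{eqn:Z}
f\ge\tfrac12f_{\epsilon,\eta'}+g>0,\qquad
|E|\le Cn_{\epsilon,\eta'}+C(d_K+\eta')g\le C(d_K+\eta')f.
\end{equation}
By Lemma~\ref{lem:scales}, \eqref{eqn:PK}, and the bound $g\le C$,
\[
P_\epsilon|E|\le o(1)f_{\epsilon,\eta'}+C(d_K+\eta')P_{d_K+\eta'}\,g.
\]
Also $|A_\delta|\le CP_\epsilon$. Using \eqref{eqn:small} and
\eqref{eqn:conv}, we conclude that
\[
A_\delta(Z)=(A(X)+o(1))f\qquad\text{as }d_K+\eta\to0.
\]

On the other hand, fix $s>0$ and let $\eta$ be small with respect to
$s$. On $\{d_K\ge s\}$, the field $Z$ is the sum of $G_{\eta'}$ and a
positive multiple of a mollification of $W$. So $0<|Z|\le C\lambda(Z)$
there, with $C$ independent of $s$. Moreover $A_\delta\to A$ uniformly
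on this set.

Fixing one small $s$ and using (i) gives the first inequality. Letting
$s\to0$ gives the second.
\end{proof}

The inequalities \eqref{eqn:control} are preserved under convex
combinations of fields $Z$. Write
$\rho_\eta(e):=\rho_{\eta^2,\eta}(e)$.

\begin{lemma}\label{lem:paths}
There is a function $\kappa'(\eta)$ tending to zero with $\eta$, such
that the following holds. If $\eta$ is small, $\eta'\le\eta$, and
$e\pm\kappa'(\eta)\in I$, then there are concatenations of positive
paths from $\rho_\eta(e-\kappa'(\eta))$ to $\rho_{\eta'}(e)$, and from
$\rho_{\eta'}(e)$ to $\rho_\eta(e+\kappa'(\eta))$.
\end{lemma}

\begin{proof}
First keep $\eta$ fixed and lower $\epsilon$ from $\eta^2$ to
$\eta'^2$. Parametrize this by $[0,1]$ so that $\sqrt{\epsilon/\eta}$
varies linearly. The derivative of $\rho_{\epsilon,\eta}(e)$ is then
$(\xi+e\lambda)_\epsilon$ times a number in $[0,\sqrt\eta]$.

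Next, with $\epsilon=\eta'^2$, interpolate linearly from
$\rho_{\epsilon,\eta}(e)$ to $\rho_{\epsilon,\eta'}(e)$. The two
averages have total weight $1-O(\sqrt\eta)$, and
$|\varsigma_\eta-\varsigma_{\eta'}|\le2\eta$.

In both stages, let $Z$ be the field of the current $2$-form. By
\eqref{eqn:control}, the derivative of the path evaluated on $Z$ is at
most $C(\kappa(\eta)+\sqrt\eta)\lambda_\epsilon(Z)$ in absolute value.
The derivative with respect to $e$ evaluated on $Z$ is at least
$\lambda_\epsilon(Z)/C$. So the path, traversed in either direction,
becomes positive if we simultaneously increase $e$ at a large constant
multiple of the speed $\kappa(\eta)+\sqrt\eta$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ineq}}

\emph{Step 1.} We compute the limiting helicity. Let $A$ and $A'$ be
linear combinations of $\xi$ and $\lambda$, where $A'$ is a potential
for $\nu'$. As in the proof of \eqref{eqn:Lk2}, the symmetric
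expression $\int S_{\eta^2,\eta}A\wedge dS_{\eta^2,\eta}A'$ converges
to
\[
\langle A,A'\rangle:=\int A(X)\,d\nu'+\int_{Y\setminus K}A\wedge dA'.
\]
So $H(d\rho_\eta(e))$ converges uniformly on $I$ to the polynomial
$H(e):=\langle\xi+e\lambda,\xi+e\lambda\rangle$. By (i) and (iii),
$H'\ge0$. By (ii) and Stokes' theorem,
\[
H(e_*)-\tfrac12e_*H'(e_*)=\langle\xi,\xi+e_*\lambda\rangle=\int\xi(X)\,d\m.
\]
Thus we must show that $H'(e_*)\ge2H(e_*)/e_*$. This is clear if
$H(e_*)=0$. Otherwise shrink $I$ so that $H\ne0$ on $I$, and set
$h:=\op{sign}(H)\sqrt{|H|}$. We must then show that
$h'(e_*)\ge h(e_*)/e_*$.

\medskip
\emph{Step 2.} We control the spectral invariants uniformly in $\eta$.
Fix $t>0$ and an interval $J=[e_1,e_2]$ in the interior of $I$. The
paths $e\mapsto\rho_\eta(e)$ are positive, by Lemma~\ref{lem:control}.

For a fixed small $\eta_1$, the convergence in
Proposition~\ref{prop:spec}(a) is uniform along $\rho_{\eta_1}(e)$,
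because the functions are monotone and their limit is continuous. The
helicity is monotone along the paths of Lemma~\ref{lem:paths} and has
the same sign at both ends, so it does not vanish on them. Hence
Proposition~\ref{prop:spec}(b) applies to these paths. Choosing first
$\eta_1$ small and then $j$ large, we obtain
\begin{equation}\label{eqn:unif}
\big|c_j^\pm(d\rho_\eta(e))/\sqrt j-h(e)\big|\le t
\qquad\text{for all }\eta\le\eta_1,\ e\in J.
\end{equation}
Fix this $j$. Also fix $L$ larger than all the numbers
$|c_j^\pm(d\rho_\eta(e))/e|$ with $\eta\le\eta_1$ and $e\in J$.

\medskip
\emph{Step 3.} We claim that if $\alpha$ is an orbit set of
$d\rho_\eta(e)$ with $\ell:=\int_\alpha\partial_e\rho_\eta\le L$, then
\begin{equation}\label{eqn:action}
\int_\alpha\rho_\eta(e)=e\ell+o(1)\qquad\text{as }\eta\to0,
\end{equation}
uniformly in $e$ and $\alpha$.

By \eqref{eqn:control}, the total length of $\alpha$ is at most $CL$.
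Suppose that such orbits come arbitrarily close to $K$ along a sequence
$\eta\to0$. Compare one of them with the orbit of $X$ through a nearby
point of $K$. The distance between the two is an upper bound for $d_K$.
So by \eqref{eqn:Z} and Gronwall's inequality, this distance tends to
zero on bounded time intervals. The periods are bounded above, and they
are bounded below because the directions converge to $X$. We thus
obtain a closed orbit of $X$ in $K$, contrary to assumption.

Hence, for small $\eta$, the orbit set $\alpha$ stays a definite
distance from $K$. By (ii), $\int_\alpha S_{\eta^2,\eta}\xi=0$. Since
$|\varsigma_\eta|\le\eta$, this proves \eqref{eqn:action}.

\medskip
\emph{Step 4.} Apply Proposition~\ref{prop:spec}(c) to the path
$\rho_\eta(e)$ for $e\in J$. For almost every $e$, either $c'(e)>L$, or
Step 3 applies to the resulting orbit set. In both cases
$c'(e)\ge c(e)/e-o(1)$. Since $c$ is nondecreasing,
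\[
c(e_2)-c(e_1)\ge\int_J\frac{c(e)}e\,de-o(1).
\]
Divide by $\sqrt j$ and use \eqref{eqn:unif}. Letting $\eta\to0$ and
then $t\to0$ gives $h(e_2)-h(e_1)\ge\int_Jh(e)e^{-1}de$. As $J$ is
arbitrary, $h'(e_*)\ge h(e_*)/e_*$. \qed

\section{Proof of the main theorem}\label{sec:proof}

Assume that $X$ has no closed orbit and that the conclusion of
Theorem~\ref{thm:main} is false. For a compact invariant set $K$, let
$\mc P(K)$ be the compact convex set of invariant probability measures
on $K$.

The functions $\Lk(\nu,\cdot)$ on $\mc P(Y)$ are continuous and affine,
and they have no common zero. So finitely many of them have no common
zero. Separating the image of $\mc P(Y)$ under these from the origin,
we find an invariant measure $\nu_0$ with
\begin{equation}\label{eqn:nu0}
\Lk(\nu_0,\mu)>0\qquad\text{for all }\mu\in\mc P(Y).
\end{equation}

\subsection{The chain recurrent case}\label{sec:cr}

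Suppose that the flow on $Y$ is chain recurrent. By
Lemma~\ref{lem:gauge}, $\nu_0$ has a potential which is positive on
$X$. Apply Proposition~\ref{prop:ineq} with $K=Y$. For every $\m$ with
$|\nu_0|\le C\m$, and for every $e_*\ne0$, we get
\begin{equation}\label{eqn:all}
\Lk(\nu_0,\m)\ge\Lk(\m,\m)/e_*.
\end{equation}
Since $e_*$ is arbitrary, $\Lk(\m,\m)=0$ for all such $\m$. Taking
$\m=2|\nu_0|+t\nu_0$ and differentiating at $t=0$ gives
$\Lk(\nu_0,|\nu_0|)=0$. This contradicts \eqref{eqn:nu0}.

From now on, assume that the chain recurrent set $\mc R$ is not all of
$Y$.

\subsection{An innermost chain component}\label{sec:inner}

We use Conley's theory \cite{conley}. The connected components of
$\mc R$ are compact and invariant, and the flow restricted to each is
chain recurrent. Moreover there is a function $f$, which can be taken
smooth \cite{hs}, such that $Xf<0$ off $\mc R$ and $f(\mc R)$ is
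nowhere dense.

Let $\mc T$ be the set of components of the level sets of $f$ at values
outside $f(\mc R)$. These are disjoint closed surfaces transverse to
$X$. Each one separates $Y$, and so is a torus by the Poincar\'e--Hopf
theorem. Each of its two closed sides $V$ has $b_1(V)=1$ and
$b_2(V)=0$.

Choose a maximal nested family of such sides. It has no smallest
member, since any $V$ can be shrunk to a nearby level. So its
intersection $K$ is the intersection of a sequence of members with
$V_{n+1}\subset\op{int}V_n$. The set $K$ is nonempty, compact, and
connected.

\begin{lemma}
$K$ is a component of $\mc R$.
\end{lemma}

\begin{proof}
If some $T\in\mc T$ met $K$, it would lie in every $\op{int}V_n$. Since
$Y\setminus V_n$ is connected, one side of $T$ would then lie in $K$,
contradicting maximality. So $f(K)\subset f(\mc R)$, and $f$ is
constant on $K$.

Infinitely many $V_n$ are invariant in the same time direction, and
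hence so is $K$. Therefore $K\subset\mc R$. The component of $\mc R$
containing $K$ misses every $\partial V_n$, so it equals $K$.
\end{proof}

Let $\theta_n$ be a closed $1$-form generating $H^1(V_n;\R)$. For an
invariant measure $\mu$ on $K$, define its \emph{flux}
$F_n(\mu):=\int\theta_n(X)\,d\mu$. By Alexander duality, $A_\mu$ is
exact on $Y\setminus K$ if and only if all $F_n(\mu)$ vanish. Define
\begin{align*}
\mc P_0&:=\{\mu\in\mc P(K)\mid F_n(\mu)=0\text{ for all }n\},\\
\mc O&:=\{\text{invariant measures $\nu$ on $K$}\mid\Lk(\nu,\cdot)>0\text{ on }\mc P_0\}.
\end{align*}
If $\mu\in\mc P_0$, then by \eqref{eqn:Lk2} it has zero linking number
with the restriction of $\nu_0$ to each $Y\setminus V_n$. It follows
from \eqref{eqn:nu0} that $\nu_0|_K\in\mc O$. In particular $\mc O$ is
nonempty.

\begin{lemma}\label{lem:wind}
For some $n$, the form $\theta_n$ is not exact on any neighborhood of
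$K$.
\end{lemma}

\begin{proof}
This is clear if some flux is nonzero. Otherwise $\mc P_0=\mc P(K)$.
Take $\nu\in\mc O$. By Lemma~\ref{lem:gauge}, after adding an exact
form we have $A_\nu(X)>0$ on $K$, and hence on some $V_n$. Also $A_\nu$
is exact off $K$. So for $m>n$, every orbit leaves
$V_n\setminus\op{int}V_m$ in both time directions. This region is
therefore a product, and $\theta_n$ is not exact on $V_m$.
\end{proof}

Fix such an $n$, and write $\theta=\theta_n$ and $F=F_n$. All the
fluxes are multiples of $F$.

\begin{lemma}\label{lem:P0}
$\mc P_0$ is nonempty.
\end{lemma}

\begin{proof}
If not, then $F$ has constant sign on $\mc P(K)$. By
Lemma~\ref{lem:gauge}, some $V=V_m$ has a map to $S^1$ whose derivative
along $X$ is nowhere zero. Reversing time if necessary, assume that $X$
points into $V$. Choose a fiber $\Sigma$ transverse to $\partial V$,
and let $g:\Sigma\to\Sigma$ be the return map. The flow gives a
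homotopy equivalence from the mapping torus of $g$ to $V$.

Since $b_2(V)=b_3(V)=0$, the Wang sequence shows that $1$ is not an
eigenvalue of $g$ on $H_1(\Sigma;\R)$. It is an eigenvalue on
$H_0(\Sigma;\R)$. So some iterate of $g$ has nonzero Lefschetz number.
This gives a closed orbit of $X$, a contradiction.
\end{proof}

\subsection{Dehn filling}

\begin{lemma}\label{lem:fill}
Let $\nu\in\mc O$, and let $\m\ge0$ be an invariant measure on $K$ with
$|\nu|\le C\m$. If $e_*\ne0$ and $F(\m)=e_*F(\nu)$, then
\[
\Lk(\nu,\m)\ge\Lk(\m,\m)/e_*.
\]
\end{lemma}

\begin{proof}
We will apply Proposition~\ref{prop:ineq} on a different rational
homology sphere. The proof has three steps.

\emph{Step 1.} The image of $\mc P(K)$ under $(F,\Lk(\nu,\cdot))$ is a
compact convex set which misses the ray $\{0\}\times(-\infty,0]$. So
there is $t\ne0$ such that $\Lk(\nu,\cdot)+tF>0$ on $\mc P(K)$. By
Lemma~\ref{lem:gauge}, there is a smooth function $g_0$ such that
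\[
\lambda:=A_\nu+t\theta+dg_0
\]
is positive on $X$ throughout some $V=V_m$.

We claim that
\begin{itemize}
\item[($*$)] $\lambda$ is not exact on any connected closed surface
$\Sigma\subset V\setminus K$ which bounds a region $U$ with
$K\subset U\subset V$.
\end{itemize}
Indeed, $H^1(\Sigma;\R)=H^1(U;\R)\oplus H^1(Y\setminus U;\R)$. The
class of $A_\nu$ lies in the second summand. The class of $t\theta$
lies in the first, and it is nonzero by Lemma~\ref{lem:wind}.

\medskip
\emph{Step 2.} We extend $\lambda$ over a filling of $V$. Identify a
collar of $T=\partial V$ with $T\times(-\delta,0]$, so that
$X=\pm\partial_s$. There $\lambda=\ell+dg$, where $\partial_sg\ne0$ and
$\ell$ is a linear form on $T$. By ($*$), $\ell\ne0$.

Attach $T\times[0,2]$, and call the enlarged manifold $V^+$. Extend $g$
so that $\partial_sg\ne0$ for $s\le1$, so that $g$ depends only on $s$
for $s\ge1$, and so that $g$ is constant near $s=2$. Then $\lambda$ is
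closed and nowhere zero on $V^+\setminus K$, and ($*$) holds for $V^+$.

Attach a solid torus whose meridian has nonzero periods for both $\ell$
and $\theta$. The result $Y'$ is a rational homology sphere. Use polar
coordinates $(r,x)$ on the meridian disc and an angle $y$ along the
core, so that $\ell=p\,dx+q\,dy$ with $p\ne0$. On the solid torus set
\[
\lambda:=q'dy+\chi(r)(\ell-q'dy),\qquad q'=\pm1.
\]
Here $\chi=r^2$ near $0$, $\chi'>0$ on $(0,1)$, and $\chi-1$ vanishes
to infinite order at $r=1$. Then
$\lambda\wedge d\lambda=pq'\chi'\,dr\wedge dx\wedge dy$. Choose $q'$ so
that this has the sign of $e_*$. Since $d\lambda$ is $\chi'/r$ times a
smooth form whose wedge product with $\lambda$ is nowhere zero,
condition (iii) holds.

Extend $X|_V$ to a nowhere vanishing field on $Y'$. The measure
$\m-e_*\nu$ has zero flux. So $A_{\m-e_*\nu}|_V$ extends to a potential
$\xi$ which is exact on $Y'\setminus K$. Thus (i) and (ii) hold.

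\medskip
\emph{Step 3.} We verify (iv). Given a small $s>0$, let $\Omega$
consist of $\{d_K<s\}$ together with all points that can be reached
from it by $\lambda$-positive paths in $Y'\setminus K$. This set is
open. We claim that its frontier is empty.

Let $N$ be the union of $T\times(1,2]$ and the solid torus. A torus
acts on $N$ preserving $\lambda$, and near each point some circle
subgroup has $\lambda$-positive orbits. Composing a short path with
many turns of this circle makes it positive without moving its
endpoints. So the frontier misses $N$.

Elsewhere off $K$, we can write $\lambda=dz$ in convex charts. In such
a chart $\Omega$ is empty, or everything, or of the form $\{z>z_0\}$.
So a component $\Sigma$ of the frontier is a closed leaf of $\lambda$.
Let $U\subset V^+$ be the region it bounds. By ($*$), $U$ is disjoint
from $K$. Then $\lambda$ is closed on $U$ and vanishes on $\partial U$.
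Since $H^1(U;\R)\to H^1(\partial U;\R)$ is injective, $\lambda$ is the
differential of a function on $U$ which is constant on the boundary.
Such a function has an interior critical point, a contradiction.

Hence $\Omega=Y'$. The same argument with $-\lambda$ completes the
proof of (iv). Proposition~\ref{prop:ineq} now gives
$e_*^{-1}\Lk(\m-e_*\nu,\m)\le0$, as desired.
\end{proof}

\subsection{Conclusion of the proof}

If $F$ vanishes on $\mc P(K)$, then Lemma~\ref{lem:fill} gives
\eqref{eqn:all} for every $e_*\ne0$, with $\nu_0$ replaced by any
element of $\mc O$. This leads to a contradiction as in
\S\ref{sec:cr}. So assume that $F$ does not vanish identically. All
measures below are invariant measures on $K$.

Let $\m\ge0$ have nonzero flux, and set $k(\m):=\Lk(\m,\m)/F(\m)^2$.
Consider the linear functional
\[
\varphi(\nu):=\Lk(\m,\nu)-k(\m)F(\m)F(\nu).
\]
We claim that $\varphi\ge0$ on $\mc O$. If $F(\nu)\ne0$, this follows
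by applying Lemma~\ref{lem:fill} to $\m+t|\nu|$ and letting
$t\downarrow0$. Any other $\nu\in\mc O$ can be approached along a line
in $\mc O$ by measures of nonzero flux.

Give the space of linear functionals the topology of pointwise
convergence. The set $\{\Lk(\mu,\cdot)\mid\mu\in\mc P_0\}$ is compact
and convex. It does not contain $0$, because $\mc O$ is nonempty. So
the cone that it generates is closed. If $\varphi$ were outside this
cone, then there would be $\nu$ with $\varphi(\nu)<0$ and
$\Lk(\nu,\cdot)\ge0$ on $\mc P_0$. Adding a small multiple of an
element of $\mc O$ would contradict the claim.

Hence $\varphi=\Lk(\mu,\cdot)$ for some $\mu$ with $F(\mu)=0$. The
measure $w_\m:=(\m-\mu)/F(\m)$ then satisfies
\[
F(w_\m)=1,\qquad\Lk(w_\m,\cdot)=k(\m)F.
\]
For two such measures $\m$ and $\m'$, symmetry gives
$k(\m)=\Lk(w_\m,w_{\m'})=k(\m')$. So there is a constant $k$ such that
$\Lk(\m,\m)=kF(\m)^2$ for all $\m\ge0$ with nonzero flux. By continuity
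and polarization, $\Lk(\nu,\mu)=kF(\nu)F(\mu)$ for all $\nu$ and $\mu$.

Finally take $\nu\in\mc O$, and take $\mu\in\mc P_0$ using
Lemma~\ref{lem:P0}. The left side is positive and the right side is
zero. This contradiction proves Theorem~\ref{thm:main}. \qed

\section{Steady Euler flows}\label{sec:euler}

We now prove Corollary~\ref{cor:main}(c). Use the metric for which $X$
is a steady Euler flow. Let $\lambda$ be the $1$-form dual to $X$, and
let $\omega:=\iota_X\vol$. The Euler equations say that $d\omega=0$ and
$\iota_Xd\lambda=-dB$ for a smooth function $B$. In particular $B$ and
$d\lambda$ are invariant under the flow. Suppose that there is no
closed orbit, and let $\mu$ be given by Theorem~\ref{thm:main}.

\medskip
\emph{Step 1.} Let $U$ be the preimage of the set of regular values of
$B$. It is a union of one-parameter families of invariant tori. By
Sard's theorem and the coarea formula, $U\cup\op{Crit}(B)$ has full
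measure.

The forms $\omega$ and $d\lambda$ vanish on these tori. So on $U$ we
can write $\omega=dB\wedge\alpha_0$ and $d\lambda=dB\wedge\alpha_1$,
where $\alpha_0$ and $\alpha_1$ are closed on each torus $T$. The form
$\alpha_0|_T$ is nowhere zero, $\alpha_0(X)=0$, and $\alpha_1(X)=1$.
Hence
\[
p:=\int_T\alpha_1\wedge\alpha_0\Big/\int_T\lambda\wedge\alpha_0
\]
is a smooth function on $U$, constant on each torus, with
$0<p\le1/\min|X|^2$.

Choose smooth cutoff functions $\chi_n(B)\in[0,1]$, compactly supported
in $U$, such that $\chi_n=1$ near the support of $\chi_{n-1}$ and the
sets $\{\chi_n=1\}$ exhaust $U$. The form $\chi_np\,dB$ is closed, so
it equals $du_n$ for uniformly bounded functions $u_n$. The $2$-forms
$\Omega_n:=d(e^{-u_n}\lambda)$ are uniformly bounded.

\medskip
\emph{Step 2.} Where $\chi_n=1$ we have
$\Omega_n=dB\wedge e^{-u_n}(\alpha_1-p\lambda)$. On each torus, the
second factor is closed and has zero cup product with $\alpha_0$. It is
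therefore cohomologous to $f_n\alpha_0$, with $f_n$ constant on the
torus. Wedging with $\lambda$, which is closed on $T$, shows that the
$f_n$ are uniformly bounded. Thus $\Omega_n=f_n\omega+dB\wedge dg_n$
for a smooth function $g_n$. Define
\[
\lambda_n:=e^{-u_n}\lambda+\chi_{n-1}g_n\,dB.
\]
Then
\[
\lambda_n(X)\ge1/C,\qquad
d\lambda_n=(1-\chi_{n-1})\Omega_n+\chi_{n-1}f_n\omega.
\]
So the forms $d\lambda_n$ are uniformly bounded. On the invariant set
$E_n:=\op{Crit}(B)\cup\{\chi_{n-1}=1\}$, the form $d\lambda_n$ is
$\omega$ times a bounded invariant function. Its restriction to $E_n$
is therefore $T_{\nu_n}$ for an invariant measure $\nu_n$. It follows
that
\[
\frac1C\le\int\lambda_n(X)\,d\mu=\int_YA_\mu\wedge d\lambda_n
=\Lk(\mu,\nu_n)+\int_{Y\setminus E_n}A_\mu\wedge d\lambda_n.
\]
The first term on the right is zero. The second tends to zero, because
$A_\mu\in L^1$ and the volume of $Y\setminus E_n$ tends to zero. This
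contradiction completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{abo} G. Alberti, S. Baldo, and G. Orlandi, \emph{Functions
with prescribed singularities}, J. Eur. Math. Soc. 5 (2003).

\bibitem{arnold} V. I. Arnold, \emph{The asymptotic Hopf invariant and
its applications}, Selecta Math. Soviet. 5 (1986).

\bibitem{cv} K. Cieliebak and E. Volkov, \emph{A note on the stationary
Euler equations of hydrodynamics}, Ergodic Theory Dynam. Systems 37
(2017).

\bibitem{conley} C. Conley, \emph{Isolated invariant sets and the Morse
index}, CBMS Regional Conference Series 38, 1978.

\bibitem{cghr} D. Cristofaro-Gardiner, M. Hutchings, and V. Ramos,
\emph{The asymptotics of ECH capacities}, Invent. Math. 199 (2015).

\bibitem{eg} J. Etnyre and R. Ghrist, \emph{Contact topology and
hydrodynamics I}, Nonlinearity 13 (2000).

\bibitem{fh} J. Fish and H. Hofer, \emph{Almost existence from the
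feral perspective and some questions}, arXiv:2006.16351.

\bibitem{ghys} \'E. Ghys, \emph{Right-handed vector fields \& the
Lorenz attractor}, Jpn. J. Math. 4 (2009).

\bibitem{hs} S. Hafstein and S. Suhr, \emph{Smooth complete Lyapunov
functions for ODEs}, J. Math. Anal. Appl. 499 (2021).

\bibitem{obg} M. Hutchings and C. H. Taubes, \emph{Gluing
pseudoholomorphic curves along branched covered cylinders I, II},
J. Symplectic Geom. 5 (2007) and 7 (2009).

\bibitem{shs} M. Hutchings and C. H. Taubes, \emph{The Weinstein
conjecture for stable Hamiltonian structures}, Geom. Topol. 13 (2009).

\bibitem{js} R. Jerrard and H. M. Soner, \emph{Functions of bounded
higher variation}, Indiana Univ. Math. J. 51 (2002).

\bibitem{km} P. Kronheimer and T. Mrowka, \emph{Monopoles and
three-manifolds}, Cambridge Univ. Press, 2007.

\bibitem{kup} K. Kuperberg, \emph{A smooth counterexample to the
Seifert conjecture}, Ann. of Math. 140 (1994).

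\bibitem{marty} T. Marty, \emph{Skewed Anosov flows are orbit
equivalent to Reeb-Anosov flows in dimension 3}, arXiv:2301.00842.

\bibitem{mcduff} D. McDuff, \emph{Applications of convex integration to
symplectic and contact geometry}, Ann. Inst. Fourier 37 (1987).

\bibitem{prt} D. Peralta-Salas, A. Rechtman, and F. Torres de Lizaur,
\emph{A characterization of 3D steady Euler flows using commuting
zero-flux homologies}, Ergodic Theory Dynam. Systems 41 (2021).

\bibitem{prasad} R. Prasad, \emph{Volume-preserving right-handed vector
fields are conformally Reeb}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem{rechtman} A. Rechtman, \emph{Existence of periodic orbits for
geodesible vector fields on closed 3-manifolds}, Ergodic Theory Dynam.
Systems 30 (2010).

\bibitem{struwe} M. Struwe, \emph{Existence of periodic solutions of
Hamiltonian systems on almost every energy surface}, Bol. Soc. Brasil.
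Mat. 20 (1990).

\bibitem{sullivan} D. Sullivan, \emph{Cycles for the dynamical study of
foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).

\bibitem{sun} W. Sun, \emph{An estimate on energy of min-max
Seiberg--Witten Floer generators}, Math. Res. Lett. 26 (2019).

\bibitem{tw} C. H. Taubes, \emph{The Seiberg--Witten equations and the
Weinstein conjecture}, Geom. Topol. 11 (2007).

\bibitem{tsf} C. H. Taubes, \emph{Asymptotic spectral flow for Dirac
operators}, Comm. Anal. Geom. 15 (2007).

\bibitem{tobs} C. H. Taubes, \emph{An observation concerning uniquely
ergodic vector fields on 3-manifolds}, arXiv:0811.3983.

\end{thebibliography}
\end{document}
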